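\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\NN}{\mathcal N}
\newcommand{\diff}{\mathrm d}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\hor}{\mathrm h}
\newcommand{\ver}{\mathrm v}

\begin{document}

\title[Finite dimensional Morse theory for the Hamiltonian action]{Finite dimensional Morse theory for the Hamiltonian action on aspherical symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finite dimensional reduction in the sense of Conley--Zehnder and Chaperon exists on every closed symplectic manifold whose symplectic form vanishes on $\pi_2$, and more generally for every closed weakly exact Lagrangian in a symplectic manifold of bounded geometry. No assumption on curvature, polarizations, or Chern and Maslov classes is needed. The action is replaced by a smooth function on a manifold of geodesic polygons whose vertices carry Lagrangian planes, and the planes evolve by a discrete heat equation. A length--area argument shows that the bounded gradient lines below a given level form an isolated invariant set, whose Conley index we estimate by continuation. As a consequence, the intersection theorems of Gromov, Floer, and Hofer in this setting follow from finite dimensional Morse theory, without holomorphic curves or elliptic equations.
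\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a connected symplectic manifold of dimension $2n$, and let $H:[0,1]\times M\to\R$ be a smooth compactly supported Hamiltonian. The vector field defined by $\imath_{X_H}\omega=-\diff H$ generates an isotopy $\phi_t$. The fixed points of $\phi=\phi_1$, as well as the intersections of a Lagrangian $L$ with $\phi(L)$, are critical points of an action functional, and Arnold's conjectures predict that they obey the laws of finite dimensional Morse theory.

On the torus, Conley and Zehnder \cite{CZ} gave a literal explanation of this fact. They replaced the action by a function on a finite dimensional manifold, proved that its bounded gradient lines form an isolated invariant set, and computed the Conley index of this set. Chaperon \cite{Cha} found an elementary version of the reduction by means of broken trajectories. Methods of this kind were then extended to cotangent bundles \cite{LS,Kra}, to projective spaces and some toric manifolds \cite{For,Giv,AIS}, and to surfaces and certain non-positively curved manifolds \cite{Sik,Fl86}. Each of these extensions uses special geometry of $M$. The general theorems were obtained in a different way, by Gromov \cite{Gro}, Floer \cite{Fl88,Fl89}, and Hofer \cite{Hof}, who studied the Cauchy--Riemann equation instead of a gradient flow.

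Asselle and Starostka \cite{AS} ask how far the classical variational approach can be pushed. They construct a Morse complex for the action in cotangent bundles, where the linear structure of the fibers is essential, and suggest that larger classes of manifolds should be accessible. In this paper we show that the classical approach, in its strongest, finite dimensional form, reaches the whole weakly exact case.

We say that $(M,\omega)$ has \textit{bounded geometry} if there is a compatible almost complex structure $J$ such that the metric $\omega(\cdot,J\cdot)$ is complete, has positive injectivity radius, and the curvature tensor and $J$ have bounded covariant derivatives of all orders. Closed manifolds, cotangent bundles of closed manifolds, and completions of Liouville domains are examples. Throughout the paper $M$ has bounded geometry and $L\subset M$ is a closed connected Lagrangian which is \textit{weakly exact}, meaning that $\omega$ vanishes on $\pi_2(M,L)$. A point $\phi(y)\in L\cap\phi(L)$ is called \textit{contractible} if the path $t\mapsto\phi_t(y)$ is trivial in $\pi_1(M,L)$. Cohomology is taken with $\Z_2$-coefficients, $CH^*$ denotes the cohomological Conley index, and
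$$b(L):=\dim H^*(L),\qquad \nu(r):=\#\{m\in\Z^n\ |\ \pi|m|\le r\}.$$

\begin{thm}\label{thm:main}
Assume that $L\cap\phi(L)$ is finite. Then there is $C>0$ with the following property. For every $r\ge C$ there exist a finite dimensional Riemannian manifold $X$, smooth maps $G:X\to\R$ and $\ev:X\to L$, and a compact isolated invariant set $I$ of $-\nabla G$ such that:
\begin{enumerate}
\item The critical points of $G$ in $I$ are labelled by distinct pairs $(p,m)$, where $p\in L\cap\phi(L)$ is contractible and $m\in\Z^n$ satisfies $\pi|m|\le r+C$. All such pairs with $\pi|m|\le r-C$ occur. The critical point $(p,m)$ is non-degenerate if the intersection at $p$ is transverse.
\item $I$ has a Morse decomposition with one Morse set $M_p$ for each contractible $p$, and $\ev(M_p)=\{p\}$.
\item $CH^*(I)$ is a faithful $H^*(L)$-module, and $\dim CH^*(I)\ge b(L)\,\nu(r-C)$.
\end{enumerate}
\end{thm}

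The label $m$ records a geodesic in the Lagrangian Grassmannian. If a polarization is available, this label is not needed and one obtains a generating function in the usual sense, for every $\phi$.

\begin{thm}\label{thm:polarized}
Assume that $TM$ has a Lagrangian subbundle with bounded covariant derivative whose restriction to $L$ is homotopic to $TL$ through Lagrangian subbundles. Then, for every $\phi$, there exist a smooth function $S$ on a finite dimensional Riemannian manifold and a compact isolated invariant set $I$ of $-\nabla S$ with the following properties. The critical points in $I$ correspond bijectively to the contractible points of $L\cap\phi(L)$, transverse intersections give non-degenerate critical points, and the homotopy Conley index of $I$ is the Thom space of a vector bundle over $L$.
\end{thm}

Let $\mathrm{cl}(L)$ be the largest number of classes of positive degree in $H^*(L)$ with non-zero product. Since $\nu(r+C)/\nu(r-C)\to1$ as $r\to\infty$, Theorem~\ref{thm:main} has the following consequence.

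\begin{cor}[Gromov, Floer, Hofer]\label{cor:arnold}
We have $\#(L\cap\phi(L))\ge \mathrm{cl}(L)+1$, and $\#(L\cap\phi(L))\ge b(L)$ if the intersection is transverse. In particular, $\C^n$ contains no closed exact Lagrangian, and the Arnold conjecture over $\Z_2$ holds, in its cup-length and in its Betti number form, on every closed symplectic manifold with $\omega|_{\pi_2}=0$.
\end{cor}

\begin{rmk}
The inequalities in Corollary~\ref{cor:arnold} are known, and so are refinements in generalized cohomology \cite{HP}. What is new, to our knowledge, is the existence of the finite dimensional models in this generality, together with a construction which is independent of holomorphic curves. Our argument does not cover discs or spheres of non-zero area. Microlocal sheaf theory gives another approach without holomorphic curves, in cotangent bundles \cite{Gui} and, using additional brane data, in Weinstein manifolds \cite{NS,IK}; see also \cite{Tam} for closed manifolds. It produces categories rather than functions. \qed
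\end{rmk}

We now describe the construction. The symplectic area of a polygon with edges $\delta_k$ has gradient approximately $-\frac12J(\delta_{k-1}+\delta_k)$. This vanishes on zigzags, so the area alone has spurious critical points. In lattice field theory the phenomenon is known as fermion doubling \cite{NN}. Chaperon's function avoids it by a quadratic correction which depends on a Lagrangian splitting, and on a general manifold such a splitting does not exist. The resulting obstruction is familiar from Floer homotopy theory \cite{CJS} and from twisted generating functions \cite{ACGK}.

We make the splitting an unknown: each vertex carries its own Lagrangian plane. The function $G$ is the corrected action plus a small multiple of a regularized length of the path of planes. For a suitable metric, the gradient flow moves the planes by a discrete heat equation, which keeps neighboring planes close. The price is a factor coming from the loop space of the Lagrangian Grassmannian, reminiscent of the loop space coefficients of \cite{BC}. This factor grows polynomially and can therefore be divided out.

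It remains to show that the edges of the polygons stay short along bounded gradient lines. For this we combine weak exactness with the Courant--Lebesgue length--area argument. On a lattice, small local energy immediately implies short edges, so no regularity theory is required.

The paper is organized as follows:
\begin{itemize}
\item In Section 2 we fix the setting and recall what we need about the Conley index and the Lagrangian Grassmannian.
\item In Section 3 we define the discrete action and its gradient flow.
\item In Section 4 we prove the a priori estimates for bounded flow lines.
\item In Section 5 we compute the Conley index for the trivial isotopy.
\item In Section 6 we compare the indices at the two ends of the isotopy.
\item In Section 7 we prove the results stated above.
\end{itemize}

\section{Preliminaries}

\subsection{The geometric setting}
We denote the parameter of the isotopy by $\lambda\in[0,1]$ and set $L_\lambda:=\phi_\lambda(L)$. After a reparametrization we may assume that $H_\lambda=0$ for $\lambda$ near $0$ and $1$. The letter $C$ denotes constants which depend only on the data fixed in this subsection.

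Let $x$ be a Lipschitz path from $L$ to a point $\phi_\lambda(y)\in L_\lambda$. Following $x$ and then the trajectory $\mu\mapsto\phi_\mu(y)$ backwards, we obtain a path $\hat x$ with ends on $L$. Let $\mathcal P_\lambda$ be the set of those $x$ for which there is a Lipschitz map $u:[0,1]^2\to M$ with $u(1,\cdot)=\hat x$ and with the other three sides in $L$. The \textit{action}
$$\A_\lambda:\mathcal P_\lambda\to\R,\qquad \A_\lambda(x):=\int u^*\omega+\int_0^\lambda H_\mu(\phi_\mu(y))\,\diff\mu,$$
is well-defined by weak exactness, and
\begin{equation}\label{eq:dA}
\diff\A_\lambda(x)[\xi]=\int\omega(\xi,\dot x)\,\diff t .
\end{equation}
If $\lambda$ varies as well, the derivative acquires the additional term $H_\lambda(\phi_\lambda(y))\,\diff\lambda$. The constant paths in $\mathcal P_1$ are the contractible intersection points.

\begin{lem}\label{lem:iso}
The following statements hold uniformly in $\lambda$.
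\begin{enumerate}
\item For every $l$, the action is bounded on the paths in $\mathcal P_\lambda$ of length at most $l$.
\item There is $l_0>0$ with the following property. Let $u$ be a Lipschitz map of a disc whose boundary is either a loop of length $l\le l_0$, or the union of an arc in $L_\lambda$ and an arc of length $l\le l_0$. Then $|\int u^*\omega|\le Cl^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The pairs $(\lambda,x)$ with $x\in\mathcal P_\lambda$ an $l$-Lipschitz path on $[0,1]$ form a $C^0$-compact set. The action is continuous on it, since $C^0$-close paths of bounded length bound a strip of small area.

(2) In the second case, join the ends of the short arc by a path in $L_\lambda$ of length at most $Cl$. In both cases we obtain a short loop, which bounds a disc of area at most $Cl^2$ in a geodesic ball. Together with $u$ this disc forms a sphere or a disc with boundary on $L_\lambda$, whose symplectic area is zero.
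\end{proof}

Fix $\Theta=\mathrm{diag}(\theta_1,\dots,\theta_n)$ with $0<\theta_1<\dots<\theta_n<\pi$. We pull back the Hermitian bundle $TM$ to $M\times[0,1]$ and choose on it a smooth family of unitary connections $\nabla^\lambda$. We require that outside a compact set they agree with the pull-back of the canonical connection $\nabla^{LC}-\frac12J(\nabla^{LC}J)$, and that:
\begin{enumerate}
\item[(A1)] $TL$ is $\nabla^\lambda$-parallel along $L\times\{0\}$, and $TL_\lambda$ is $\nabla^\lambda$-parallel along $L_\lambda\times\{1\}$.
\item[(A2)] $\nabla^0$ is pulled back from $M$.
\item[(A3)] If $L\cap L_1$ is finite, then every $p\in L\cap L_1$ has a ball neighborhood $U_p$ with a $\nabla^1$-parallel unitary frame over $U_p\times[0,1]$. In this frame $TL=\R^n$ along $(L\cap U_p)\times\{0\}$ and $TL_1=e^{i\Theta}\R^n$ along $(L_1\cap U_p)\times\{1\}$.
\end{enumerate}
Such a family exists. Indeed, a metric connection on a Lagrangian subbundle complexifies to a unitary connection, which can be extended by a partition of unity. This gives (A1), and also a connection as in (A2). For (A3), choose frames with the required properties over $U_p\times\{0\}$ and $U_p\times\{1\}$, join them using that $U_p$ is contractible and $U(n)$ is connected, glue in the resulting flat connection with a cut-off function, and shrink $U_p$. Condition (A1) is preserved by convex combinations and $L_\lambda$ is constant near $\lambda=0,1$, so these choices can be joined to a family.

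\subsection{The Conley index}\label{s:conley}
Consider a smooth vector field on a finite dimensional manifold $X$ and a continuous map $\ev:X\to L$. A compact set is \textit{isolating} if the union $I$ of the full orbits contained in it lies in its interior. We use the following standard facts, see \cite{Con,Sal,Fl87,WY}.
\begin{enumerate}
\item[(C1)] Every neighborhood of $I$ contains an \textit{isolating block} for $I$. This is an isolating neighborhood $B$ which is a manifold with corners bounded by two faces $B^+$ and $B^-$, the vector field being transverse inwards along $B^+$ and outwards along $B^-$.
\item[(C2)] The homotopy index of $I$, and the \v Cech cohomology $CH^*(I)$ of an index pair, seen as an $H^*(L)$-module via $\ev$, are independent of the index pair and invariant under continuation.
\item[(C3)] An attractor $I'\subset I$ with dual repeller $I''$ gives a long exact sequence of modules $\cdots\to CH^*(I'')\to CH^*(I)\to CH^*(I')\to\cdots$, which is invariant under continuation. We call $CH^*(I)\to CH^*(I')$ the \textit{restriction}.
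\end{enumerate}
If $M_1,\dots,M_k$ is a Morse decomposition of $I$, then (C3) gives $\dim CH^*(I)\le\sum_i\dim CH^*(M_i)$. If moreover $\ev$ is constant on each $M_i$, then classes of positive degree act trivially on $CH^*(M_i)$, and hence every product of $k$ such classes acts trivially on $CH^*(I)$.

\subsection{Geodesics in the Lagrangian Grassmannian}
The geodesics of $\Lambda(n)=U(n)/O(n)$ starting at $\R^n$ are the curves $\gamma_A(t)=e^{itA}\R^n$, $t\in[0,1]$, with $A$ real symmetric. We normalize the invariant metric so that $\gamma_A$ has length $(\mathrm{tr}\,A^2)^{1/2}$, and identify $m\in\Z^n$ with a diagonal matrix.

\begin{lem}\label{lem:geod}
\begin{enumerate}
\item The geodesics from $\R^n$ to $e^{i\Theta}\R^n$ are the $\gamma_{\Theta+\pi m}$, $m\in\Z^n$. They are non-degenerate critical points of the energy.
\item The geodesic loops at $\R^n$ are the $\gamma_A$ with $A$ conjugate under $O(n)$ to some $\pi m$. Each conjugacy class is a Morse--Bott critical manifold of the energy. It is a real flag manifold, whose total Betti number is the number of diagonal matrices in the class.
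\end{enumerate}
\end{lem}

\begin{proof}
We have $e^{iA}\R^n=e^{iA'}\R^n$ if and only if $e^{2iA}=e^{2iA'}$. Since $e^{2i\Theta}$ has simple spectrum, this gives both lists. If $A$ has eigenvalues $\alpha_i$, the Jacobi operator along $\gamma_A$ has eigenvalues $(\alpha_i-\alpha_j)^2$, $i\le j$. So the nullity of $\gamma_A$ is the number of pairs $i<j$ with $\alpha_i-\alpha_j\in\pi\Z\setminus\{0\}$. This is zero in case (1), and it is the dimension of the conjugacy class in case (2). The Betti number is given by the Schubert cells.
\end{proof}

The same statements hold on the manifolds of broken geodesics with $N$ short pieces, since this approximation preserves critical points and nullities \cite[\S16]{Mil}.

\section{The discrete action}

In this section we define the finite dimensional gradient flow and derive its basic estimates. The construction depends on a small number $\epsilon>0$ and on an integer $N\ge1/\epsilon$. The constants $C$ and the symbols $O(\cdot)$ are uniform in $\epsilon$, $N$, and $\lambda$. We fix $\epsilon$ once and for all, so small that the finitely many error terms of size $C\epsilon$ below can be absorbed.

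\subsection{Polarized polygons}
Set $t_k=k/N$. We consider sequences $z=(x_j,\Lambda_j)_{j=0}^N$, where $x_j\in M$ and $\Lambda_j\subset T_{x_j}M$ is a Lagrangian plane, such that
$$x_0\in L,\quad \Lambda_0=T_{x_0}L,\qquad x_N\in L_\lambda,\quad\Lambda_N=T_{x_N}L_\lambda,$$
and such that consecutive points are at distance less than $2\epsilon$. For $0\le k<N$ put $\delta_k:=\exp_{x_k}^{-1}(x_{k+1})$. Let $P_k:T_{x_{k+1}}M\to T_{x_k}M$ be the backward $\nabla^\lambda$-parallel transport along the curve $\sigma\mapsto(\exp_{x_k}(\sigma\delta_k),t_k+\sigma/N)$, and put
$$\ell_k:=\mathrm{dist}(\Lambda_k,P_k\Lambda_{k+1}).$$
We denote by $X_\lambda$ the manifold of those $z$ for which all $\ell_k$ are less than $2\epsilon$ and the geodesic polygon $x$ through the points $x_j$ belongs to $\mathcal P_\lambda$. The subset
$$\NN_\lambda:=\{z\in X_\lambda\ |\ |\delta_k|\le\epsilon,\ \ell_k\le\epsilon\ \text{ for all }k\}$$
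is compact, because all vertices lie within distance $N\epsilon$ of $L$. Writing $x_N=\phi_\lambda(y)$, we regard the $X_\lambda$ as open subsets of one fixed manifold, on which we define $\ev(z):=x_0$.

A tangent vector to $X_\lambda$ is a pair $(\xi,w)$, where $\xi_j$ is the variation of $x_j$ and $w_j$ is the covariant variation of $\Lambda_j$ with respect to $\nabla^\lambda|_{M\times\{t_j\}}$. By (A1), the boundary conditions read $\xi_0\in\Lambda_0$, $\xi_N\in\Lambda_N$, $w_0=w_N=0$. For a function $f$ we denote by $\nabla_j^\hor f$ and $\nabla_j^\ver f$ its gradients with respect to $\xi_j$ and $w_j$. Finally, we set $\delta_{-1}=\delta_N=0$ and
$$q_j:=|\delta_{j-1}|+|\delta_j|+\frac1N,\qquad 0\le j\le N,$$
and we write $\|\cdot\|$ for the $\ell^2$-norm of a sequence.

\subsection{The corrected action}
Decompose $\delta_k=a_k+b_k$ with $a_k\in\Lambda_k$ and $b_k\in J\Lambda_k$. Define
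$$W_0:=\tfrac12\omega(a_0,b_0)+\tfrac12|a_0|^2,\qquad W_k:=\tfrac12\omega(a_k,b_k)\quad(k\ge1),$$
and
$$S(z):=\A_\lambda(x)+\sum_{k=0}^{N-1}W_k .$$
Then $\diff S=\sum_k\beta_k$, where the one-form $\beta_k$ is the sum of $\diff W_k$ and of the contribution of the $k$-th edge to the integral \eqref{eq:dA}.

For $0\le k_1<k_2\le N$ we consider the set of edges $K=\{k_1,\dots,k_2-1\}$ and the sets of vertices
$$\partial K:=\{k_1,k_2\}\setminus\{0,N\},\qquad K^\circ:=\{k_1,\dots,k_2\}\setminus\partial K.$$

\begin{lem}\label{lem:S}
We have
\begin{equation}\label{eq:upper}
|\beta_k(\xi,w)|\le C|\delta_k|\big(|\xi_k|+|\xi_{k+1}|\big)+C|\delta_k|^2|w_k|,
\end{equation}
and, for every $K$ as above,
\begin{equation}\label{eq:lower}
\sum_{j\in K^\circ}|\nabla^\hor_jS|^2\ \ge\ \frac14\sum_{k\in K}|\delta_k|^2-\sum_{j\in\partial K}q_j^2 .
\end{equation}
In particular, $\frac12\|\delta\|\le\|\nabla^\hor S\|\le C\|\delta\|$ and $|\nabla_j^\ver S|\le C|\delta_j|^2$.
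\end{lem}

\begin{proof}
The plane $\Lambda_k$ enters only through $W_k$, which is quadratic in $\delta_k$. This gives the last term in \eqref{eq:upper}. Now let $w=0$, and identify $T_{x_{k+1}}M$ with $T_{x_k}M$ by $P_k$, which differs from the Levi-Civita transport by $O(\epsilon)$. Up to an error $O(\epsilon)(|\xi_k|+|\xi_{k+1}|)$, the variation field along the $k$-th edge is $(1-\sigma)\xi_k+\sigma\xi_{k+1}$, and the covariant variation of $\delta_k$ is $\xi_{k+1}-\xi_k$. Since $\Lambda_k$ and $J\Lambda_k$ are Lagrangian, for $k\ge1$ we obtain
\begin{align*}
\beta_k(\xi,0)&\approx\tfrac12\omega(\xi_k+\xi_{k+1},a_k+b_k)+\tfrac12\omega(\xi_{k+1}-\xi_k,b_k-a_k)\\
&=\omega(\xi_k,a_k)+\omega(\xi_{k+1},b_k),
\end{align*}
with error $O(\epsilon)|\delta_k|(|\xi_k|+|\xi_{k+1}|)$. For $k=0$ there is the additional term $\langle\xi_1-\xi_0,a_0\rangle$, while $\omega(\xi_0,a_0)=0$. This proves \eqref{eq:upper}.

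Consecutive planes are $2\epsilon$-close. Hence, up to errors $O(\epsilon)(|\delta_{j-1}|+|\delta_j|)$ at the vertex $j$,
\begin{align*}
\nabla_0^\hor S&\approx-a_0, &\nabla_1^\hor S&\approx-J(a_1+b_0)+a_0,\\
\nabla^\hor_NS&\approx-Jb_{N-1}, &\nabla_j^\hor S&\approx-J(a_j+b_{j-1})\quad(1<j<N),
\end{align*}
and $\langle a_j,b_{j-1}\rangle=O(\epsilon)|\delta_{j-1}||\delta_j|$. Up to errors $O(\epsilon)$ times the squares of the adjacent edges, we conclude that $|\nabla_j^\hor S|^2=|a_j|^2+|b_{j-1}|^2$ for $1<j<N$, that $|\nabla_N^\hor S|^2=|b_{N-1}|^2$, and that
$$|\nabla_0^\hor S|^2+|\nabla_1^\hor S|^2\ge\tfrac13\big(|a_0|^2+|b_0|^2+|a_1|^2\big).$$
We sum over $j\in K^\circ$. The errors involve only edges in $K$ and can be absorbed. Every component $a_k$ or $b_k$, $k\in K$, which does not appear belongs to an edge adjacent to $\partial K$. This proves \eqref{eq:lower}.
\end{proof}

\subsection{The gradient flow}
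For a vector $v$ in a Euclidean space set
$$\psi(v):=\sqrt{|v|^2+N^{-2}}+\tfrac12|v|^2.$$
This function is smooth, its Hessian is at least the identity, and $|\nabla\psi(v)|\le2$ for $|v|\le1$. We define smooth functions on $X_\lambda$ by
$$\Psi:=\sum_{k=0}^{N-1}\psi(\ell_k)\ \ge\ \sum_{k=0}^{N-1}\ell_k,\qquad G_\lambda:=S+\epsilon\Psi .$$
We call $\lambda$ \textit{terminal} if $\lambda=0$, or if $\lambda=1$ and $L\cap L_1$ is finite.

\begin{lem}\label{lem:Psi}
Under a variation $(\xi,0)$, the distance $\ell_k$ changes at rate at most $C(|\delta_k|+1/N)(|\xi_k|+|\xi_{k+1}|)$. In particular $|\nabla_j^\hor\Psi|\le Cq_j$. If $\lambda$ is terminal, then $\|\nabla^\hor\Psi\|\le C\|\delta\|$.
\end{lem}

\begin{proof}
The covariant variation of $P_k$ is the integral of the curvature of $\nabla^\lambda$ along the edge, evaluated on the variation field and on the tangent vector, which has length at most $|\delta_k|+1/N$. This gives the first two claims. For $\lambda=0$ the term $1/N$ is absent by (A2).

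For $\lambda=1$ there is $d>0$ such that every path from $L$ to $L_1$ of length less than $d$ lies in some $U_p$. For such polygons $\nabla^\hor\Psi=0$ by (A3). For all others $\|\delta\|\ge dN^{-1/2}$, and hence $\|q\|\le C\|\delta\|$.
\end{proof}

For $0<j<N$, let $v_j^+$ and $v_j^-$ be the initial vectors of the short geodesics from $\Lambda_j$ to $P_j\Lambda_{j+1}$ and to $P_{j-1}^{-1}\Lambda_{j-1}$, so that $|v_j^+|=\ell_j$ and $|v_j^-|=\ell_{j-1}$. By the first variation formula, and since $\nabla\psi$ is odd,
$$-\nabla_j^\ver\Psi=\nabla\psi(v_j^+)-\nabla\psi(-v_j^-)=Q_j(v_j^++v_j^-),$$
where
$$Q_j:=\int_0^1\mathrm{Hess}\,\psi\big(\sigma v_j^+-(1-\sigma)v_j^-\big)\,\diff\sigma\ \ge\ \mathrm{Id}.$$
We endow $X_\lambda$ with the Riemannian metric $\sum_j|\xi_j|^2+\epsilon\sum_j\langle Q_jw_j,w_j\rangle$. The flow of $-\nabla G_\lambda$ is then given by
\begin{equation}\label{eq:flow}
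\dot x_j=-\nabla_j^\hor S-\epsilon\nabla_j^\hor\Psi,\qquad w_j=v_j^++v_j^--\epsilon^{-1}Q_j^{-1}\nabla_j^\ver S,
\end{equation}
where the dot is the derivative with respect to the flow time $s$, and $w_j$ is the covariant velocity of $\Lambda_j$. We write $-\nabla G_\lambda=V^\hor+V^\ver$ for the two parts of \eqref{eq:flow}.

\begin{lem}\label{lem:flow}
\begin{enumerate}
\item Along flow lines, $|\dot x_j+\nabla_j^\hor S|\le C\epsilon q_j$ and $|w_j|\le C\epsilon$.
\item $\|q\|^2\le C(\|\nabla G_\lambda\|^2+1/N)$.
\item There is $C_0>0$, independent of $N$ and $\lambda$, such that $G_\lambda>-C_0$ and $|\partial_\lambda G_\lambda|<C_0$ at every critical point of $G_\lambda$.
\item If $\lambda$ is terminal, then $V^\hor$ vanishes where $\delta=0$, and
$$\diff S[V^\hor+\tau V^\ver]\le-\tfrac18\|\delta\|^2\qquad\text{for all }\tau\in[0,1].$$
In particular, $\delta=0$ at every critical point.
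\end{enumerate}
\end{lem}

\begin{proof}
Statement (1) follows from Lemmas \ref{lem:S} and \ref{lem:Psi}. For (2), combine
$$\tfrac12\|\delta\|\le\|\nabla^\hor S\|\le\|\nabla G_\lambda\|+C\epsilon\|q\|\qquad\text{with}\qquad\|q\|\le2\|\delta\|+2N^{-1/2}.$$

By (2), at a critical point the polygon has length at most $\sqrt N\|\delta\|\le C$. So $S$ is bounded there by Lemma~\ref{lem:iso}(1), and $G_\lambda\ge S$. When $\lambda$ varies, the last vertex and the last plane move with bounded speed, and $P_k$ varies at rate $O(|\delta_k|+1/N)$ for $k<N-1$. Thus $|\partial_\lambda G_\lambda|\le C(1+\sum_k|\delta_k|)$, which proves (3).

If $\lambda$ is terminal, then $\|V^\hor\|\le C\|\delta\|$ and $\diff S[V^\hor]\le-\frac14\|\delta\|^2+C\epsilon\|\delta\|^2$, while $|\diff S[V^\ver]|\le C\epsilon\|\delta\|^2$. This gives (4).
\end{proof}

\section{Compactness of the set of bounded flow lines}

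Let $I_\lambda^c$ be the union of the full flow lines contained in $\NN_\lambda^c:=\NN_\lambda\cap\{G_\lambda\le c\}$. The aim of this section is to show that these flow lines stay away from the boundary of $\NN_\lambda$.

\begin{thm}\label{thm:compact}
For every $c>0$ there is $N_0$ such that, for all $N\ge N_0$ and all $\lambda\in[0,1]$, every point of $I_\lambda^c$ satisfies $|\delta_k|\le\epsilon/2$ and $\ell_k\le\epsilon/2$ for all $k$.
\end{thm}

\subsection{The edges}
We state the estimate for the edges for approximate gradient lines of $S$, so that it also applies to Theorem~\ref{thm:polarized}.

\begin{prop}\label{prop:edges}
There is $\eta>0$, independent of $\epsilon$, $N$, and $\lambda$, with the following property. Let $E\ge1$, and let $z:\R\to X_\lambda$ be a smooth curve such that
\begin{equation}\label{eq:hyp}
|\dot x_j+\nabla^\hor_jS|\le\eta q_j,\qquad |w_j|\le\eta,\qquad\int_s^{s+N}\|q\|^2\le E
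\end{equation}
for all $j$ and $s$. If $N$ is sufficiently large in terms of $E$, then
$$q_j(s)^2\le\frac{CE}{\log N}\qquad\text{for all }j\text{ and }s.$$
\end{prop}

\begin{proof}
By \eqref{eq:upper} and \eqref{eq:hyp} we have $|\dot x_j|\le Cq_j$. Define $u:\R\times[0,N]\to M$ by $u(s,k+\sigma):=\exp_{x_k(s)}(\sigma\delta_k(s))$ for $\sigma\in[0,1]$.

\vspace{1mm}
\textbf{Claim 1.} For every rectangle $\mathcal R=[s_1,s_2]\times[k_1,k_2]$ with set of edges $K$,
\begin{equation}\label{eq:local}
\begin{split}
\frac18\int_{s_1}^{s_2}\sum_{k\in K}|\delta_k|^2\le\ &\Big|\int_{\mathcal R}u^*\omega\Big|+\sum_{k\in K}\big(|\delta_k(s_1)|^2+|\delta_k(s_2)|^2\big)\\
&+C\sum_{j\in\partial K}\int_{s_1}^{s_2}q_j^2+C\,\frac{\mathrm{area}(\mathcal R)}{N^2}.
\end{split}
\end{equation}

In the sum $-\sum_{k\in K}\beta_k(\dot z)$, the velocity of a vertex $j\in K^\circ$ contributes
$$-\langle\nabla_j^\hor S,\dot x_j\rangle\ge|\nabla_j^\hor S|^2-C\eta q_j^2.$$
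By \eqref{eq:upper}, a vertex $j\in\partial K$ contributes at least $-Cq_j^2$, and the planes contribute at least $-C\eta\sum_{k\in K}|\delta_k|^2$. All edges adjacent to $K^\circ$ belong to $K$. So for $\eta$ small, \eqref{eq:lower} gives
$$-\sum_{k\in K}\beta_k(\dot z)\ge\frac18\sum_{k\in K}|\delta_k|^2-C\sum_{j\in\partial K}q_j^2-C\,\frac{k_2-k_1}{N^2}.$$
On the other hand, by the definition of $\beta_k$,
$$\int_{s_1}^{s_2}\sum_{k\in K}\beta_k(\dot z)=\int_{\mathcal R}u^*\omega+\sum_{k\in K}\big(W_k(s_2)-W_k(s_1)\big).$$
Since $|W_k|\le|\delta_k|^2$, the claim follows.

\vspace{1mm}
\textbf{Claim 2.} For every edge $k_0$ and every $s_0$ we have $\int_{s_0-1}^{s_0+1}|\delta_{k_0}|^2\le CE/\log N$.

Consider the measure with density $q_j(s)^2$ on $\R\times\{0,\dots,N\}$, and the boxes
$$\mathcal B_R:=\{(s,j)\ |\ |s-s_0|\le R,\ |j-k_0|\le R\}.$$
The annuli $\mathcal B_{2R}\setminus\mathcal B_R$, with $R=1,2,4,\dots$ and $R\le\sqrt N$, are disjoint and have total measure at most $2E$. Hence one of them has measure at most $\kappa:=CE/\log N$. For this $R$ we can choose $s_1\in[s_0-2R,s_0-R)$ and $s_2\in(s_0+R,s_0+2R]$ with
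$$\sum_{|j-k_0|\le2R}q_j(s_i)^2\le\frac\kappa R,\qquad i=1,2.$$
If $k_0-2R\le0$ we put $k_1=0$. Otherwise we choose an integer $k_1\in[k_0-2R,k_0-R)$ with $\int_{s_1}^{s_2}q_{k_1}^2\le\kappa/R$. In the same way we put $k_2=N$ if $k_0+2R\ge N$, and otherwise choose $k_2\in(k_0+R,k_0+2R]$ with $\int_{s_1}^{s_2}q_{k_2}^2\le\kappa/R$.

Since $4R<N$, at most one side of the resulting rectangle $\mathcal R$ lies on the boundary of the strip, and $u$ maps that side into $L$ or $L_\lambda$. By the Cauchy--Schwarz inequality, the images of the other sides have total length at most $C\sqrt\kappa$. For $N$ large, Lemma~\ref{lem:iso}(2) therefore gives $|\int_{\mathcal R}u^*\omega|\le C\kappa$. The other terms on the right-hand side of \eqref{eq:local} are at most $C\kappa+C/N$. This proves the claim.

\vspace{1mm}
Finally, the function $|\delta_k|$ has derivative at most $C(q_k+q_{k+1})$ in absolute value. By Claim 2, applied to $k$ and to the adjacent edges, its squared $H^1$-norm on every interval of length $2$ is at most $CE/\log N$. The pointwise bound follows.
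\end{proof}

\subsection{The planes}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Let $z$ be a full flow line in $\NN_\lambda^c$. Its limit sets consist of critical points, so Lemma~\ref{lem:flow}(3) gives $\int_\R\|\nabla G_\lambda\|^2\le c+C_0$. By parts (1) and (2) of the same lemma, \eqref{eq:hyp} holds with a number $E$ which depends on $c$ but not on $N$ or $\lambda$. Proposition~\ref{prop:edges} yields
\begin{equation}\label{eq:small}
q_j(s)^2\le CE/\log N,
\end{equation}
which proves the assertion about $\delta_k$.

We claim that the Lipschitz functions $\ell_k$ satisfy almost everywhere
\begin{equation}\label{eq:heat}
\dot\ell_k\le(\Delta\ell)_k+C\epsilon^{-1}(q_k^2+q_{k+1}^2),\qquad(\Delta\ell)_k:=\ell_{k-1}-2\ell_k+\ell_{k+1},
\end{equation}
with the Neumann convention $\ell_{-1}=\ell_0$, $\ell_N=\ell_{N-1}$. On the set where $\ell_k=0$, the left-hand side vanishes almost everywhere and the right-hand side is non-negative. Where $\ell_k>0$ we use the first variation formula. For $k>0$, the term $v_k^++v_k^-$ in \eqref{eq:flow} contributes
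$$-\big\langle v_k^+/\ell_k,\,v_k^++v_k^-\big\rangle\le\ell_{k-1}-\ell_k,$$
whereas $w_0=0$. In the same way the vertex $k+1$ contributes at most $\ell_{k+1}-\ell_k$. The terms $\epsilon^{-1}Q_j^{-1}\nabla_j^\ver S$ are bounded by $C\epsilon^{-1}q_j^2$, and the motion of the points contributes at most $C(q_k^2+q_{k+1}^2)$ by Lemma~\ref{lem:Psi}. This proves \eqref{eq:heat}.

Next we bound $\sum_k\ell_k$. Given $s$, there is $s'\in[s-N,s]$ with $\|q(s')\|^2\le E/N$. At time $s'$ the polygon has length at most $\sqrt E$, so $|S|$ is bounded in terms of $E$ by Lemma~\ref{lem:iso}(1). Hence so is $\epsilon\sum_k\ell_k(s')\le c-S$. Summing \eqref{eq:heat} over $k$ and integrating from $s'$ to $s$, we obtain
$$\sum_k\ell_k(s)\le\sum_k\ell_k(s')+C\epsilon^{-1}E\le E'\qquad\text{for all }s,$$
with $E'$ independent of $N$ and $\lambda$.

The matrix $e^{T\Delta}$ has non-negative entries and fixes the constants. Its expansion in the cosine basis shows that each entry is at most
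$$\frac2N\sum_{i=0}^{N-1}\exp\Big(-4T\sin^2\frac{\pi i}{2N}\Big)\le\frac2N+\frac C{\sqrt T}.$$
Duhamel's formula on $[s-T,s]$, together with \eqref{eq:small} and \eqref{eq:heat}, now gives
$$\ell_k(s)\le E'\Big(\frac2N+\frac C{\sqrt T}\Big)+\frac{CET}{\epsilon\log N}.$$
Choosing first $T$ and then $N$ large, we make the right-hand side less than $\epsilon/2$.
\end{proof}

From now on we fix a level $c_+>0$ and take $N$ large in terms of $c_+$. We call $c<c_+$ \textit{regular for $\lambda$} if it is not a critical value of $G_\lambda$ on $\NN_\lambda$. By Sard's theorem, regular values are dense. The maximum of $G_\lambda$ on a non-empty $I_\lambda^c$ is a critical value. Thus, by Theorem~\ref{thm:compact}, $\NN_\lambda^c$ is an isolating neighborhood of $I_\lambda^c$ whenever $c$ is regular. If $a<b$ are regular, then $I_\lambda^a$ is an attractor in $I_\lambda^b$.

\section{The Conley index for the trivial isotopy}

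In this section $\lambda=0$. The submanifold $Y:=\{\delta=0\}\subset X_0$ is a bundle over $L$, whose fiber over $p$ consists of broken geodesic loops in the Lagrangian Grassmannian of $T_pM=T_pL\otimes\C$ based at $T_pL$. Its structure group is $O(n)$. By \eqref{eq:flow} and Lemma~\ref{lem:flow}(4), the flow preserves each fiber, and there it is, up to a constant factor, the negative gradient flow of the energy
$$D:=N\sum_k\ell_k^2$$
for the usual product metric. So the critical points of $G_0$ are the geodesic loops. At a geodesic of length $l$ we have $D=l^2$, and $\epsilon\Psi$ equals
\begin{equation}\label{eq:h}
h(l):=\epsilon\Big(\sqrt{l^2+1}+\frac{l^2}{2N}\Big).
\end{equation}
The function $h$ is increasing, and $\epsilon l\le h(l)\le\epsilon(l+2)$ when $l^2\le2N$.

For a regular value $c>\epsilon$ we set $r_c:=h^{-1}(c)$ and $Y^c:=Y\cap\{D\le r_c^2\}$. For $N$ large we have $\ell_k\le r_c/\sqrt N<\epsilon/2$ on $Y^c$. Hence $Y^c$ is a compact manifold, along whose boundary the flow points strictly inwards.

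\begin{prop}\label{prop:thom}
For regular values $\epsilon<a<b$, the restriction $CH^*(I_0^b)\to CH^*(I_0^a)$ is isomorphic, as a map of ungraded $H^*(L)$-modules, to the restriction $H^*(Y^b)\to H^*(Y^a)$.
\end{prop}

\begin{proof}
Let $c\in\{a,b\}$. For $\tau\in(0,1]$, the vector field $V_\tau:=V^\hor+\tau V^\ver$ is the negative gradient of $G_0$ for a rescaled metric. Since $S=0$ at all critical points, Lemma~\ref{lem:flow}(4) shows that every full orbit of $V_\tau$ in $\NN_0$ lies in $Y$. Along such an orbit $G_0$ and $D$ decrease from $h(l)$ and $l^2$ respectively, where $l$ is the length of the geodesics in its $\alpha$-limit set. So the orbit lies in $\{G_0\le c\}$ if and only if it lies in $Y^c$. It follows that $\NN_0^c$ isolates the same set $I_0^c$ for all $\tau$, and that this is the maximal invariant set of $Y^c$. By continuation we may take $\tau$ as small as we wish.

The vector field $V^\hor$ and the differential $\diff S$ vanish along $Y$. Near $Y^b$, the norm $\|\delta\|$ is bounded from below by a positive multiple of the distance from $Y$. By Lemma~\ref{lem:flow}(4) with $\tau=0$, the normal Hessian of $S$ is therefore a strict Lyapunov function for the linearization of $V^\hor$ on the normal bundle of $Y$. So this linearization is hyperbolic.

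Split the normal bundle into its stable and unstable subbundles, choose adapted metrics on them, and let $\zeta=(\zeta^s,\zeta^u)$ be the fiber coordinates in a tubular neighborhood with projection $\Pi$. Since $V_\tau$ is tangent to $Y$, there is $\kappa>0$ such that, along $V_\tau$ and over $Y^b$,
$$\frac{\diff}{\diff s}|\zeta^u|^2\ge\kappa|\zeta^u|^2-O(\tau+|\zeta|)|\zeta|^2,\qquad\frac{\diff}{\diff s}|\zeta^s|^2\le-\kappa|\zeta^s|^2+O(\tau+|\zeta|)|\zeta|^2.$$
Moreover $\frac{\diff}{\diff s}D\circ\Pi\le-\kappa\tau+O(|\zeta|)$ over $\partial Y^a\cup\partial Y^b$. Here the constants may depend on $N$. Choosing first $\tau$ and then $\rho$ small, we see that
$$\{\Pi\in Y^c,\ |\zeta^s|\le\rho,\ |\zeta^u|\le\rho\},\qquad\text{with exit set }\{|\zeta^u|=\rho\},$$
gives an index pair for $I_0^c$. The two pairs are nested, and the Thom isomorphism on each component completes the proof.
\end{proof}

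The next lemma is a fibered form of the perfectness theorem of Bott and Samelson \cite{BS}. We prove it by Smith theory, following an idea of Duistermaat \cite{Dui}.

\begin{lem}\label{lem:rank}
For regular values $\epsilon<a<b$, the image of $H^*(Y^b)\to H^*(Y^a)$ is a faithful $H^*(L)$-module of dimension at least $b(L)\nu(r_a)$.
\end{lem}

\begin{proof}
The constant loops form a section of $Y^a\to L$, so $H^*(L)$ injects into $H^*(Y^a)$. Since the image contains $1$, it is faithful.

Let $F$ be the fiber of $Y^b\to L$. Lemma~\ref{lem:geod}(2) and the Morse--Bott inequalities give $\dim H^*(F)\le\nu(r_b)$. Let $\Gamma=\Z_2^n\subset O(n)$ be the diagonal subgroup. Its fixed points in $\Lambda(n)$ form the flat torus $(\R P^1)^n$. A point of $F^\Gamma$ is a broken geodesic loop in this torus, so it has a winding vector in $\Z^n$. The loops $\gamma_{\pi m}$ show that $F^\Gamma$ has at least $\nu(r_b)$ components.

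We now use the theorem of Smith and Borel \cite[\S3.10]{AP}: one has $\dim H^*(F^\Gamma)\le\dim H^*(F)$, with equality if and only if $H^*_\Gamma(F)\to H^*(F)$ is onto. In our case equality holds and both sides are $\nu(r_b)$. Hence the Leray--Hirsch theorem applies to every bundle with fiber $F$ and structure group $\Gamma$. The pull-back of $Y^b$ to the bundle of complete flags in $TL$ is such a bundle. Passing to a complete flag bundle multiplies the total Betti number by $n!$, so
$$\dim H^*(Y^b)=b(L)\nu(r_b).$$

The critical manifolds of $D$ in $Y$ are partial flag bundles of $TL$, which also satisfy the Leray--Hirsch theorem. Therefore $\dim H^*(Y^b,Y^a)\le b(L)(\nu(r_b)-\nu(r_a))$, and the claim follows from the exact sequence of the pair.
\end{proof}

\section{Functoriality}

As $\lambda$ varies, critical points may cross any given level. In this section we show that the indices at $\lambda=0$ and $\lambda=1$ can nevertheless be compared, at the cost of a shift of the level which does not depend on $N$.

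\begin{prop}\label{prop:cont}
Let $a,b$ be regular for $\lambda=0$ and let $c$ be regular for $\lambda=1$, with $a+C_0<c<b-C_0$. Then the restriction $CH^*(I_0^b)\to CH^*(I_0^a)$ factors through $CH^*(I_1^c)$ by maps of $H^*(L)$-modules.
\end{prop}

\begin{proof}
Fix $\lambda_*\in[0,1]$, a value $b_*\in(b,c_+)$ which is regular for $\lambda_*$, and an isolating block $B$ for $I_{\lambda_*}^{b_*}$ in the interior of $\NN_{\lambda_*}^{b_*}$. The set of all $(\lambda,z)$ with $z\in I_\lambda^{b_*}$ is compact. Hence, for $\lambda$ in a compact interval $\mathcal J$ which is a neighborhood of $\lambda_*$ in $[0,1]$, we have $I_\lambda^{b_*}\subset B\subset\NN_\lambda^{b_*}$, and $B$ is a block for $-\nabla G_\lambda$ with the same exit set $B^-$. Put
$$B_\lambda^t:=\big(B\cap\{G_\lambda\le t\}\big)\cup B^-.$$
If $t\le b$ is regular for $\lambda$, then $(B_\lambda^t,B^-)$ is an index pair for $I_\lambda^t$, and the restrictions are induced by the inclusions of these pairs.

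By Lemma~\ref{lem:flow}(3) and compactness, there is $T>0$ such that
$$|\partial_\lambda G_\lambda|-T\|\nabla G_\lambda\|^2\le C_0\qquad\text{on }\mathcal J\times B.$$
For $\lambda,\mu\in\mathcal J$ we define $f_{\mu\lambda}:B\to B$ as follows. Let $\lambda(\sigma)$ run from $\lambda$ to $\mu$ with unit speed, solve $z'=-T\nabla G_{\lambda(\sigma)}(z)$, and stop if $B^-$ is reached. By transversality along the faces, $f_{\mu\lambda}(z)$ is continuous in $(\lambda,\mu,z)$. Until it is stopped, a solution satisfies $\frac{\diff}{\diff\sigma}G_{\lambda(\sigma)}(z)\le C_0$. Thus
$$f_{\mu\lambda}(B_\lambda^t)\subset B_\mu^{t+C_0|\lambda-\mu|}.$$

Suppose now that $a'<b'\le b$ are regular for $\lambda$, that $a''\le b''$ are regular for $\mu$, and that
$$a'+C_0|\lambda-\mu|\le a'',\qquad b''\le b'-C_0|\lambda-\mu|.$$
Relative to $B^-$, the composition
$$B_\lambda^{a'}\xrightarrow{\ f_{\mu\lambda}\ }B_\mu^{a''}\subset B_\mu^{b''}\xrightarrow{\ f_{\lambda\mu}\ }B_\lambda^{b'}$$
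is homotopic to the inclusion, through the maps $f_{\lambda\mu'}\circ f_{\mu'\lambda}$ with $\mu'$ between $\lambda$ and $\mu$. Each map is homotopic to the identity of $B$, so it induces a map of $H^*(L)$-modules. Hence the restriction from $b'$ to $a'$ at $\lambda$ factors through the restriction from $b''$ to $a''$ at $\mu$.

Choose a partition $0=\lambda_0<\dots<\lambda_k=1$ such that each $[\lambda_i,\lambda_{i+1}]$ lies in one of the intervals $\mathcal J$. Since regular values are dense and the inequalities in the statement are strict, there are values $a_i\le b_i$, regular for $\lambda_i$, with $(a_0,b_0)=(a,b)$, with $a_k=b_k=c$, and such that $a_{i+1}-a_i$ and $b_i-b_{i+1}$ are at least $C_0(\lambda_{i+1}-\lambda_i)$. Applying the previous paragraph $k$ times proves the proposition.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
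In this proof $C$ may depend on the fixed number $\epsilon$. Given a large $r$, set $c_+:=\epsilon r+C_0+3$ and take $N$ large. Choose
$$c\in(\epsilon r,\epsilon r+1),\quad a\in(\epsilon r-C_0-1,\epsilon r-C_0),\quad b\in(\epsilon r+C_0+1,c_+),$$
with $c$ regular for $\lambda=1$ and $a,b$ regular for $\lambda=0$. We take $X:=X_1$, $G:=G_1$, and $I:=I_1^c$.

(1) By Lemma~\ref{lem:flow}(4) and \eqref{eq:flow}, a point is critical if and only if the polygon is constant at a contractible intersection point $p$ and $v_j^++v_j^-=0$ for all $j$. In the frame (A3), the second condition says that the planes are equally spaced along a geodesic from $\R^n$ to $e^{i\Theta}\R^n$. By Lemma~\ref{lem:geod}(1) this geodesic is $\gamma_{\Theta+\pi m}$ for a unique $m$. Its length $l$ differs from $\pi|m|$ by a bounded amount, and the critical value is $\A_1(p)+h(l)$. For $N$ large, the description of the labels follows from \eqref{eq:h}.

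Suppose that $p$ is transverse. In the frame (A3), $\Psi$ depends only on the planes, and $\diff S$ vanishes whenever the polygon is constant at $p$. So the Hessian of $G$ is the direct sum of the Hessian of $S$ in the variables $x_j$ and of the Hessian of $\epsilon\Psi$ in the variables $\Lambda_j$. By transversality, $\|\delta\|$ is bounded from below by a positive multiple of $\max_j\mathrm{dist}(x_j,p)$ near the constant polygon. Since $\|\nabla^\hor S\|\ge\frac12\|\delta\|$, the first summand is non-degenerate. The gradient of $\Psi$ is obtained from the gradient of $\frac12\sum_k\ell_k^2$ by applying the invertible operators $Q_j$. So the second summand is non-degenerate by Lemma~\ref{lem:geod}(1).

(2) Let $M_p$ be the set of points of $I$ whose polygon is constant at $p$. By Lemma~\ref{lem:flow}(4) these compact sets are invariant, and $S$ decreases strictly along every other orbit in $I$. The limit sets of such an orbit lie in sets $M_p$ and $M_{p'}$ with $\A_1(p)>\A_1(p')$. Hence the $M_p$, ordered by action, form a Morse decomposition.

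(3) By Propositions \ref{prop:thom} and \ref{prop:cont}, the map in Lemma~\ref{lem:rank} factors through $CH^*(I)$. So $CH^*(I)$ is faithful and has dimension at least $b(L)\nu(r_a)$. Finally, $r_a\ge a/\epsilon-2\ge r-C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:arnold}]
We may assume that $L\cap\phi(L)$ consists of $k<\infty$ points. By Theorem~\ref{thm:main}(3) the set $I$ is non-empty, so $k\ge1$. By part (2) and Subsection~\ref{s:conley}, every product of $k$ classes of positive degree annihilates $CH^*(I)$. Since this module is faithful, $k\ge\mathrm{cl}(L)+1$.

If the intersection is transverse, the Morse inequalities give
$$k\,\nu(r+C)\ \ge\ \dim CH^*(I)\ \ge\ b(L)\,\nu(r-C).$$
As $\nu(r)$ is asymptotic to a positive multiple of $r^n$, letting $r\to\infty$ yields $k\ge b(L)$.

A compact subset of $\C^n$ can be displaced by a compactly supported Hamiltonian isotopy, so $\C^n$ contains no closed exact Lagrangian. If $M$ is closed and $\omega|_{\pi_2(M)}=0$, the diagonal is weakly exact in $(M\times M,\omega\oplus-\omega)$, and its intersections with its image under $\mathrm{id}\times\phi$ are the fixed points of $\phi$.
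\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polarized}]
Let $\mathcal L$ be the given subbundle. After a homotopy supported near $L$ we may assume that $\mathcal L|_L=TL$. Put $\mathcal L_\mu:=(\phi_\mu)_*\mathcal L$, and assign to each polygon in $\mathcal P_\lambda$ the planes
$$\Lambda_j:=\mathcal L_{\lambda t_j}(x_j).$$
The boundary conditions hold, and $\ell_k\le C(|\delta_k|+1/N)$, where the constants now also depend on $\mathcal L$. So for small $\rho$ and $N\ge1/\rho$, the manifold of polygons with edges shorter than $2\rho$ embeds in $X_\lambda$. We restrict $S$ to it and use the product metric.

The gradient of the restriction has components $\nabla_j^\hor S+O(|\delta_j|^2)$. For small $\rho$ its norm is therefore comparable to $\|\delta\|$, and its flow lines satisfy the first two conditions in \eqref{eq:hyp}. In particular, for every $\lambda$ the critical points are exactly the constant paths in $\mathcal P_\lambda$. As in the proof of Theorem~\ref{thm:main}(1), transverse intersections give non-degenerate critical points.

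The critical values are uniformly bounded by Lemma~\ref{lem:iso}(1). Hence all full flow lines in the compact set $\{\max_k|\delta_k|\le\rho\}$ satisfy the third condition in \eqref{eq:hyp}, with $E$ independent of $N$ and $\lambda$. By Proposition~\ref{prop:edges}, for $N$ large this compact set is isolating for every $\lambda$. So its maximal invariant sets are related by continuation.

For $\lambda=0$ the only critical value is $0$, and the maximal invariant set is the manifold of constant paths, a copy of $L$. It is a Morse--Bott critical manifold, because the norm of the gradient is comparable to the distance from it. Its Conley index is therefore the Thom space of its negative normal bundle.
\end{proof}

\end{document}
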